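\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tO}{\tilde{\mathcal O}}
\newcommand{\cO}{\mathcal O}

\title{An Accelerated Algorithm for Submodular Minimization\\
with $\tO(n/\epsilon)$ Function Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Submodular function minimization is a basic problem of discrete optimization in
which the objective is accessible only through its values. For a function on $n$
elements with range $[-1,1]$, the best published bounds for reaching additive error
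$\epsilon$ are $\tO(n/\epsilon^2)$ queries, by stochastic subgradient descent, and
$\tO(n^2)$ queries, by cutting planes. Whether the first bound can be accelerated has
remained open. In this work, we prove that
$\cO(n\epsilon^{-1}\log^6(2n/\epsilon))$ queries suffice for every real-valued
submodular function with this range. As in accelerated variance-reduced
derivative-free methods, the algorithm computes one full gradient per epoch at a
pivot, and then drives a momentum variable with cheap estimates of gradient
differences. The variance of these estimates is too large for the usual analysis.
We arrange instead that the inner loop preserves a Gibbs measure exactly, and that
the friction accompanying the noise is the Hessian of a function of size
$\tO(\epsilon)$.
\end{abstract}

\section{Introduction}

A function $f$ on the subsets of $[n]=\{1,\dots,n\}$ is \emph{submodular} if
$f(A)+f(B)\ge f(A\cup B)+f(A\cap B)$ for all $A,B$. Cuts in graphs and hypergraphs,
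matroid ranks and entropies are examples. We study the problem
\begin{equation}\label{eq:problem}
f^*:=\min_{S\subseteq[n]}f(S),\qquad f:2^{[n]}\to[-1,1],
\end{equation}
where an algorithm can only ask for values $f(S)$. The goal is to find a set of value
at most $f^*+\epsilon$ with few queries.

Problem~\eqref{eq:problem} amounts to minimizing a non-smooth convex function, the
Lov\'asz extension, over the unit cube. A full subgradient costs $n$ queries.
Chakrabarty, Lee, Sidford and Wong~\cite{clsw} observed that \emph{differences} of
subgradients can be sampled much more cheaply. Axelrod, Liu and Sidford~\cite{als}
developed this into an algorithm with $\tO(n/\epsilon^2)$ queries.\footnote{The notation
$\tO$ hides powers of $\log(2n/\epsilon)$.} Their dependence on $n$ is nearly linear, but
the dependence on $\epsilon$ was left open. The rate $1/\epsilon^2$ is that of
subgradient descent, and once $\epsilon\le n^{-1/2}$ it gives nothing over the
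$\tO(n^2)$ queries of cutting-plane methods~\cite{lsw}. The rate $n/\epsilon$ is known for
special cases such as matroid intersection with a rank oracle~\cite{clssw}. Can it be
reached for \emph{every} submodular function?

We answer this question positively (Corollary~\ref{cor:main}). Our starting point is
the design that Chen, Orvieto and Lucchi~\cite{col} used to accelerate derivative-free
optimization (DFO) of smooth finite sums. Their method computes an accurate gradient,
coordinate by coordinate, at a pivot. It estimates the remaining part of a smoothed
gradient with a few queries per step, and uses momentum that is tied to the pivot.

The difficulty in transferring this design is the variance. Our estimator costs
$\tO(1)$ queries, but its variance can stay of constant order near the optimum, and
the cube has Euclidean diameter $\sqrt n$. An analysis that uses only these two facts
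gives $n/\epsilon^2$ again, with or without momentum. We get around this with an inner
loop that runs in continuous time and has an explicit invariant measure, so that the
noise cannot pile up in the momentum. The price is a friction force. We choose it to be
a total time derivative along the trajectory, so that it enters the analysis only
through a small boundary term.

\section{Related Work}

\paragraph{Submodular minimization.}
Polynomial-time solvability is due to Gr\"otschel, Lov\'asz and Schrijver~\cite{gls}.
Cutting planes use $\tO(n^2)$ queries~\cite{lsw}, and $\cO(n^2\log n)$ queries give an
exact minimizer if computation is unrestricted~\cite{jiang}. For additive error
$\epsilon$, the bound $\tO(n^{5/3}/\epsilon^2)$ of~\cite{clsw} was improved to
$\tO(n^{3/2}/\epsilon^2)$ in~\cite{hrrs} and to $\tO(n/\epsilon^2)$ in~\cite{als}, which is
the closest work to ours. Sampling a gradient difference by bisection is an idea
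from~\cite{clsw}. In~\cite{clsw,als} it needs preprocessing proportional to the number
of coordinates that changed, whereas the sampler below needs only the pivot.
Smoothing and acceleration have been applied to explicitly decomposable
functions~\cite{sk}, and to reduce parallel depth at a cost of $\tO(n^2/\epsilon^2)$
queries~\cite{cgjs}.

\paragraph{Variance reduction and momentum.}
Pivot gradients come from SVRG~\cite{svrg}. They were combined with momentum in
Katyusha~\cite{katyusha} and Varag~\cite{varag}, and in the DFO setting in~\cite{col}.
Randomized smoothing as a route to acceleration appears in~\cite{dbw}. We tie the
iterates to the pivot with a Bregman proximal term~\cite{ct}, generated by the objective
itself.

\paragraph{Dynamics with an exact invariant measure.}
Our inner loop is a piecewise deterministic Markov process~\cite{davis}, simulated by
Poisson thinning~\cite{ls}. That such processes stay exact when they use stochastic
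gradients and a reference point is known from the zig-zag sampler~\cite{zigzag}; see
\cite{pbps} for a recent accelerated sampler built on a reference gradient. We also
borrow small exact velocity jumps from~\cite{mrz}, the $\ell_1$ kinetic energy
from~\cite{ndl}, and pairwise momentum-conserving noise from dissipative particle
dynamics~\cite{ew}. The fact that Hessian damping is a total derivative is used
in~\cite{aabr}, Hamiltonian flows are used for optimization in~\cite{fw}, and
Lemma~\ref{lem:virial} is a form of the classical virial identity.

\section{Background and Notation}

We write $e_i$ for the unit vectors, $\one_S$ for the indicator vector of $S$,
$Q=[0,1]^n$, and $\{y>\theta\}=\{i:y_i>\theta\}$. Throughout, $n\ge2$ and
$\ell=\lceil\log_2n\rceil$.
\begin{mdframed}
\textbf{(A1)}\quad $f:2^{[n]}\to[-1,1]$ is submodular and $f(\emptyset)=0$.
\end{mdframed}
The last condition is obtained by subtracting $f(\emptyset)$ and halving. We count
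queries to $f$, and allow exact real arithmetic and exact sampling from one-dimensional
distributions.

\paragraph{The coordinate-wise gradient.}
For $y\in\R^n$, list the elements as $\sigma_1,\dots,\sigma_n$ by decreasing $y$, with a
fixed rule for ties. The sets $\{\sigma_1,\dots,\sigma_k\}$, $0\le k\le n$, are the
\emph{prefixes} of $y$. Define
\[
g(y)_{\sigma_k}=f(\{\sigma_1,\dots,\sigma_k\})-f(\{\sigma_1,\dots,\sigma_{k-1}\}),
\qquad \hat f(y)=\ip{g(y)}{y}.
\]
Computing $g(y)$ takes $n$ queries, and $\ip{g(y)}{\one_S}=f(S)$ for each prefix $S$.
We use the classical facts~\cite{edmonds,lovasz}
\begin{equation}\label{eq:lovasz}
\hat f(y)=\max_{z\in\R^n}\ip{g(z)}{y},\qquad
\hat f(x)=\int_0^1f(\{x>\theta\})\,d\theta\quad(x\in Q).
\end{equation}
Thus $\hat f$ is convex and $\min_Q\hat f=\hat f(x^*)=f^*$, where $x^*$ is the indicator
of a fixed minimizing set. If $P$ is the set of positive coordinates of $g(y)$, then
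$\|g(y)\|_1=2\ip{g(y)}{\one_P}-f([n])\le2f(P)-f([n])\le3$. Hence $\hat f$ is $3$-Lipschitz
for $\|\cdot\|_\infty$.

\paragraph{The pivot.}
Given a pivot $\tilde x\in\R^n$, we relabel the elements so that the order of $\tilde x$ is
$1,2,\dots,n$, and set
\[
\tilde g=g(\tilde x),\qquad r(S)=f(S)-\ip{\tilde g}{\one_S},\qquad
D(y)=\hat f(y)-\ip{\tilde g}{y}.
\]
By~\eqref{eq:lovasz}, $r$ is non-negative and submodular, with $r(\emptyset)=r([n])=0$.
The Bregman divergence $D$ is non-negative, $6$-Lipschitz for $\|\cdot\|_\infty$, and
zero at $\tilde x$. We measure the quality of a pivot by
\begin{equation}\label{eq:merit}
\Gamma(\tilde x):=\ip{g(\tilde x)}{\tilde x-x^*}=\hat f(\tilde x)-f^*+D(x^*).
\end{equation}

Write $i-1$ in binary with $\ell$ digits, the most significant first. Let $T_k$ be the set
of elements whose $k$-th digit is $0$, and let $k(i,j)$ be the first digit in which $i$ and
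$j$ differ. If $i<j$ and $k=k(i,j)$, then $i\in T_k$ and $j\notin T_k$. A \emph{block of
level $k$} is a maximal set of elements sharing their first $k-1$ digits. Put
\[
a^k=\sum_{m<k}2^{\ell-m+1}\one_{T_m}\qquad(1\le k\le\ell+1).
\]
This vector is constant on blocks of level $k$ and drops by $2^{\ell-k+2}$ from each block
to the next. Consequently, for $k\le\ell$ and $0\le u\le2^{\ell-k+1}$,
\begin{equation}\label{eq:sep}
(a^k+u\one_{T_k})_i\ge(a^k+u\one_{T_k})_j+2\qquad\text{if $i<j$ and $k(i,j)<k$.}
\end{equation}

\paragraph{Smoothing.}
Let $\mu>0$ satisfy $\kappa:=(\ell+1)\mu\le\frac12$. Define
\[
\xi=\eta+\sum_{k=1}^{\ell}s_k\one_{T_k}\in[0,\kappa]^n,\qquad f_\mu(y)=\E\,\hat f(y+\xi).
\]
Here each $s_k$ is uniform on $[0,\mu]$, each $\eta_i$ is the average of two such uniform
variables, and all variables are independent. The density of $\xi$ is Lipschitz with
compact support, so $f_\mu$ is $C^2$ with bounded Hessian. Also $|f_\mu-\hat f|\le3\kappa$
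and $\nabla f_\mu(y)=\E\,g(y+\xi)$. Adding a constant to all coordinates does not change
$g$, so the rows of the Hessian sum to zero:
\begin{equation}\label{eq:laplacian}
\nabla^2f_\mu(y)=\sum_{i<j}w_{ij}(y)\,(e_j-e_i)(e_j-e_i)^\top,\qquad
w_{ij}:=-\partial_i\partial_jf_\mu .
\end{equation}
Lemma~\ref{lem:cross} shows that $w_{ij}\ge0$.

\paragraph{Estimation by second differences.}
Let $y$ have distinct coordinates, and let $i\in T\subseteq[n]$ and $j\notin T$. With
$S=\{l\in T:y_l>y_i\}\cup\{l\notin T:y_l>y_j\}$, set
\begin{equation}\label{eq:c}
c^T_{ij}(y)=f(S\cup\{i\})+f(S\cup\{j\})-f(S)-f(S\cup\{i,j\})\ \ge0 .
\end{equation}
For $Y\in[0,\frac32]^n$ with distinct coordinates and $i<j$, we abbreviate
$c_{ij}(Y)=c^{T_k}_{ij}(Y+a^k)$ with $k=k(i,j)$. Lemma~\ref{lem:decomp} shows that
\begin{equation}\label{eq:svrg}
g(Y)=\tilde g+\sum_{i<j}c_{ij}(Y)\,\one\{Y_j>Y_i\}\,(e_j-e_i).
\end{equation}
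One term of this sum can be sampled with $\cO(\ell)$ queries (Lemma~\ref{lem:samplers}).

\section{Algorithm and Analysis}\label{sec:algo}

Algorithm~\ref{alg:main} proceeds in epochs. Within an epoch it moves a position
$x\in Q$ and a momentum $p\in\R^n$. The velocity is $v=\operatorname{sign}(p)$, taken
coordinate-wise, and $\tau=\mu/n$ plays the role of a temperature. The inner loop has
three parts.
\begin{enumerate}
\item \emph{Flight.} Between jumps, $\dot x=v$ and $\dot p=-\tilde g$. When $x_i$ reaches
$0$ or $1$, the sign of $p_i$ is reversed. This motion has a closed form and uses no
queries.

\item \emph{Gradient samples.} For $u>0$ let $\delta(u)=\frac12\min\{1,\mu/u\}$. For $i<j$
let
\[
b_{ij}(x)=2\sum_{k<k(i,j)}\int_0^2\delta(u)\,w_{ij}(x+a^k+u\one_{T_k})\,du .
\]
With $Y=x+\xi$, define a finite measure $\lambda_x$ on pairs
$(\omega,\delta)\in\R^n\times(0,\frac12]$ by
\begin{equation}\label{eq:lambda}
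\begin{aligned}
\int\psi\,d\lambda_x={}&2\sum_{i<j}\E\Big[c_{ij}(Y)\one\{Y_j>Y_i\}\,
\psi\big(e_j-e_i,\delta(Y_j-Y_i)\big)\Big]\\
&+\sum_{i<j}b_{ij}(x)\Big[\psi\big(e_j-e_i,\tfrac12\big)+\psi\big(e_i-e_j,\tfrac12\big)\Big].
\end{aligned}
\end{equation}
The first line carries the gradient difference in~\eqref{eq:svrg}. The second line,
which we call \emph{padding}, is symmetric in $\omega$ and contributes only friction.

\item \emph{Jumps.} An event of type $(\omega,\delta)$ occurs at rate
\begin{equation}\label{eq:rate}
\frac1\tau\Big(\frac1\delta+\ip v\omega\Big)\,\lambda_x(d\omega,d\delta).
\end{equation}
It replaces $p$ by $p-\tau\delta Z\omega$, where $Z$ is a fresh exponential variable of mean
$1$. The rate is non-negative because $|\ip v\omega|\le2\le1/\delta$.
\end{enumerate}

\begin{algorithm}[h]
\caption{Accelerated submodular minimization}\label{alg:main}
\begin{algorithmic}
\REQUIRE smoothing parameters $\mu_1,\dots,\mu_K$.
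\STATE Set $\tilde x^0=0$.
\FOR{$s=1,\dots,K$}
\STATE Set $\tilde x=\tilde x^{s-1}$, $\mu=\mu_s$, $\tau=\mu/n$, and relabel by the order of $\tilde x$.
\STATE \textbf{Pivot gradient:} compute $\tilde g=g(\tilde x)$.
\STATE Draw $x_0$ uniformly from a cube of side $\mu$ in $Q$ containing the projection of
$\tilde x$ on $Q$.
\STATE Draw $p_0$ uniformly from $[-\tau,\tau]^n$ and $t$ uniformly from $[0,4]$.
\STATE Run the inner loop from $(x_0,p_0)$ until time $t$ (Section~\ref{sec:sim}).
\STATE Set $\tilde x^s=x_t+\xi$ with a fresh $\xi$.
\ENDFOR
\ENSURE the prefix of $\tilde x^K$ with the smallest value of $f$.
\end{algorithmic}
\end{algorithm}

\subsection{Mean and Variance of the Gradient Estimator}

All error terms will be multiples of $\varsigma:=\kappa\ln(n/\mu)$. Since
$\mu\le\frac14$, we have $\ln(n/\mu)\ge2$ and $\mu\le\kappa/2\le\varsigma/4$. Define
\[
\Phi(x)=2\sum_{k=1}^{\ell}\int_0^2\delta(u)
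\big[f_\mu(x+a^k+u\one_{T_k})-f_\mu(a^k+u\one_{T_k})\big]\,du .
\]
The next lemma takes the place of the usual variance bound. It identifies the weighted
second moment of the samples, exactly, as the Hessian of a small function.

\begin{lemma}[Moments]\label{lem:moments}
Assume \textbf{(A1)}. For all $x\in Q$,
\[
\int\omega\,d\lambda_x=2\big(\nabla f_\mu(x)-\tilde g\big),\qquad
\int\delta\,\omega\omega^\top d\lambda_x=\nabla^2\Phi(x),\qquad
|\Phi(x)|+\|\nabla\Phi(x)\|_1\le9\varsigma .
\]
\end{lemma}

It follows that the mean force on $p$ is $-\nabla U(x)-\nabla^2\Phi(x)v$, where
\begin{equation}\label{eq:U}
U(x):=2f_\mu(x)-\ip{\tilde g}{x},\qquad |U(x)-\hat f(x)-D(x)|\le6\kappa .
\end{equation}
The factor $2$ in~\eqref{eq:lambda} therefore adds the proximal term $D$ to the objective.

\subsection{Analysis of One Epoch}

In the next three statements the pivot $\tilde x$ is fixed, at $\ell_\infty$-distance at most
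$2\kappa$ from $Q$. Expectations are over the randomness of the epoch.

\begin{lemma}[Energy]\label{lem:energy}
Assume \textbf{(A1)}. The inner loop preserves the measure with density
$\exp(-(U(x)+\|p\|_1)/\tau)$ on $Q\times\R^n$. Moreover, for every $t\ge0$,
\[
\E\big[\hat f(x_t)-f^*+D(x_t)+\|p_t\|_1\big]\le\hat f(\tilde x)-f^*+26\varsigma .
\]
\end{lemma}

\begin{lemma}[Virial inequality]\label{lem:virial}
Assume \textbf{(A1)}. Then
\[
\int_0^4\E\ip{\nabla U(x_t)}{x_t-x^*}\,dt\le\int_0^4\E\|p_t\|_1\,dt
+\hat f(\tilde x)-f^*+45\varsigma .
\]
\end{lemma}

\begin{theorem}\label{thm:epoch}
Assume \textbf{(A1)}. The pivot $\tilde x^+$ produced by the epoch satisfies
\[
\E\,\Gamma(\tilde x^+)\le\tfrac58\,\Gamma(\tilde x)+21\varsigma .
\]
\end{theorem}

Together with the cost of an epoch (Theorem~\ref{thm:cost}), this gives the main result.

\begin{mdframed}
\begin{corollary}\label{cor:main}
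Assume \textbf{(A1)} and let $0<\epsilon\le1$. Put $L=\ln(2n/\epsilon)$ and
$\Delta_s=3(3/4)^s$. Let $K$ be the first index with $\Delta_K\le\epsilon/2$, and let
$\mu_s=\Delta_s/(CL^2)$ for a sufficiently large absolute constant $C$. Then
Algorithm~\ref{alg:main} returns a set $S$ with $\E f(S)\le f^*+\epsilon$, and its expected
number of function queries is
\[
\cO\Big(\frac n\epsilon\,\log^6\frac{2n}\epsilon\Big).
\]
With an extra factor $\log(2/\beta)$, the query bound holds in the worst case and
$f(S)\le f^*+\epsilon$ holds with probability at least $1-\beta$.
\end{corollary}
\end{mdframed}

\begin{proof}[Proof sketch]
There are three steps, which the appendix carries out in full.
\begin{enumerate}
\item The initial density is at most a suitable multiple of the invariant one, and this
remains true at all times. So the expected energy exceeds its initial value by at most
$\tO(n\tau)=\tO(\mu)$, however many jumps occur.
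\item The time average of $\ip{\nabla U(x)}{x-x^*}$ is at most that of the kinetic energy,
up to boundary terms. The friction equals $\frac d{dt}\nabla\Phi(x_t)$, so it changes these
terms by only $\cO(\varsigma)$. With the first step, $\Gamma$ contracts in constant time.
\item The jump rate is $\tO\big((1+D(x)/\mu)/\tau\big)$. The proximal term keeps
$\E D(x_t)=\cO(\Delta_s)$, so epoch $s$ costs $\tO(n/\Delta_s)$ queries.\qedhere
\end{enumerate}
\end{proof}

\begin{remark}[Range of the improvement]
The number of queries is subquadratic whenever $\epsilon\ge n^{-1+c}$ for a constant $c>0$.
The bound of~\cite{als} needs $\epsilon\ge n^{-1/2+c}$. Integrality is not used anywhere.
If $f$ does take integer values in $[-M,M]$, applying the corollary to $f/M$ with
$\epsilon=1/(2M)$ finds an exact minimizer with $\tO(nM)$ queries.
\end{remark}

\begin{remark}[Computation]
The algorithm performs $\mathrm{poly}(n,1/\epsilon)$ arithmetic operations in expectation.
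The improvement concerns queries: unlike~\cite{als}, we do not obtain an additional
running time that is nearly linear in their number.
\end{remark}

\section{Simulating the Inner Loop}\label{sec:sim}

The rates~\eqref{eq:rate} involve expectations, but these never have to be computed. We
generate \emph{proposals} $(\omega,\delta)$ at rate $\frac2{\tau\delta}\lambda_x$ and accept
each one with probability $\frac12(1+\delta\ip v\omega)$. Two samplers and one envelope
are needed.

\begin{lemma}[Samplers]\label{lem:samplers}
Assume \textbf{(A1)}. Once $\tilde g$ is known, each of the following takes $\cO(\ell)$
queries, for $y\in\R^n$ and $Y\in[0,\frac32]^n$ with distinct coordinates.
\begin{enumerate}
\item $\mathsf{Grid}(y,T)$ returns $(i,j)\in T\times([n]\setminus T)$ with probability
$c^T_{ij}(y)/3$, and nothing with the remaining probability.
\item $\mathsf{Cut}(Y,\theta)$, defined when $r(\{Y>\theta\})>0$, returns the pair $i<j$ with
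probability $c_{ij}(Y)\one\{Y_i\le\theta<Y_j\}/r(\{Y>\theta\})$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Envelope]\label{lem:envelope}
Assume \textbf{(A1)}. For $x^\circ\in Q$, one can compute with $\cO(n)$ queries a step
function $R:\R\to[0,\infty)$ such that $\int R\le3D(x^\circ)+108\kappa$ and
$r(\{Y>\theta\})\le R(\theta)$ for all $\theta$ and all $Y$ with
$\|Y-x^\circ\|_\infty\le2\kappa$.
\end{lemma}

We recompute $R$ at the current position at times $0,\kappa,2\kappa,\dots$. Since
$\|v\|_\infty\le1$ and $\|\xi\|_\infty\le\kappa$, it is valid for $Y=x_t+\xi$ at all times.
Let $I=\int_0^2\delta(u)\,du=\frac\mu2(1+\ln(2/\mu))$. Proposals come from three kinds of
Poisson clocks. Each ring uses the current $x$ and fresh randomness.

\paragraph{Short pairs.} For each $k\le\ell$, a clock rings at rate $24/\tau$. Set
$Y=x+\xi$ and call $\mathsf{Grid}(Y+a^k,T_k)$. If it returns $(i,j)$ with $k(i,j)=k$ and
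$0<Y_j-Y_i\le\mu$, propose $(e_j-e_i,\frac12)$.

\paragraph{Long pairs.} One clock rings at rate $\frac8{\tau\mu}\int R$. Draw $\theta$ with
density proportional to $R$ and set $Y=x+\xi$. With probability
$r(\{Y>\theta\})/R(\theta)$, call $\mathsf{Cut}(Y,\theta)$. If it returns $(i,j)$ with
$Y_j-Y_i>\mu$, propose $(e_j-e_i,\delta(Y_j-Y_i))$.

\paragraph{Padding.} For each $k<m\le\ell$, a clock rings at rate $48I/(\tau\mu)$. Draw
$u\in[0,2]$ with density $\delta(u)/I$. Set $y=x+a^k+u\one_{T_k}+\xi^{(m)}$, where
$\xi^{(m)}=\xi-s_m\one_{T_m}$, and call $\mathsf{Grid}(y,T_m)$. If it returns $(i,j)$ with
$k(i,j)=m$ and $0<y_j-y_i\le\mu$, propose $(\pm(e_j-e_i),\frac12)$ with a uniform sign.

\begin{theorem}\label{thm:cost}
Assume \textbf{(A1)}, and let $\tilde x$ be at $\ell_\infty$-distance at most $2\kappa$ from
$Q$. The procedure above simulates the inner loop exactly. The expected number of queries
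in the epoch is
\[
\cO\Big(\frac{n\ell}{\mu}\Big[\ell^2\ln\frac n\mu+\frac{\Gamma(\tilde x)+44\varsigma}{\mu}\Big]\Big).
\]
\end{theorem}

\section{Conclusion}

A submodular function with range $[-1,1]$ can be minimized to additive error $\epsilon$ with
$\tO(n/\epsilon)$ queries. The algorithm keeps the pivot, the cheap gradient differences
and the momentum of accelerated DFO, and controls the noise by an exact balance with a
Hessian friction. We do not prove a matching lower bound. It is known that
$\tilde\Omega(1/\epsilon)$ rounds of queries can be necessary~\cite{cck}, but this does not
force $n$ queries per round. The logarithmic factors and the arithmetic cost have not
been optimized.

\newpage
\appendix
\noindent{\huge Appendix}
\begin{itemize}
\item Appendix~\ref{app:est} establishes the properties of the gradient estimator and proves
Lemma~\ref{lem:moments}.
\item Appendix~\ref{app:epoch} proves Lemmas~\ref{lem:energy} and~\ref{lem:virial} and
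Theorem~\ref{thm:epoch}.
\item Appendix~\ref{app:sim} proves the results of Section~\ref{sec:sim}.
\item Appendix~\ref{app:main} deduces Corollary~\ref{cor:main}.
\end{itemize}
Assumption \textbf{(A1)} is in force throughout.

\section{Gradient estimation around a pivot}\label{app:est}

\subsection{The gradient difference}

\begin{mdframed}
\begin{lemma}\label{lem:decomp}
Let $Y\in[0,\frac32]^n$ have distinct coordinates. For $1\le k\le\ell+1$,
\[
g(Y+a^k)-\tilde g=\sum_{i<j:\ k(i,j)\ge k}c_{ij}(Y)\,\one\{Y_j>Y_i\}\,(e_j-e_i).
\]
The case $k=1$ is Eq.~\eqref{eq:svrg}.
\end{lemma}
\end{mdframed}

\begin{proof}
Consecutive entries of $a^{\ell+1}$ drop by $2$, so $Y+a^{\ell+1}$ has the order of the
pivot. This is the case $k=\ell+1$.

For $k\le\ell$, follow $Y+a^k+u\one_{T_k}$ as $u$ increases from $0$ to $2^{\ell-k+1}$, where
it equals $Y+a^{k+1}$. The order within $T_k$ does not change, nor does the order within
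its complement. By~\eqref{eq:sep}, elements of different blocks of level $k$ never meet.
So the order changes only as follows: for each pair $i<j$ with $k(i,j)=k$ and $Y_j>Y_i$,
element $i$ overtakes $j$ at $u=Y_j-Y_i$.

At that moment $i$ and $j$ are adjacent, and the elements ahead of them form the set $S$
in the definition~\eqref{eq:c} of $c^{T_k}_{ij}(Y+a^k)$. The swap changes the $i$-th entry
of $g$ from $f(S\cup\{i,j\})-f(S\cup\{j\})$ to $f(S\cup\{i\})-f(S)$, an increase of
$c_{ij}(Y)$. The $j$-th entry decreases by the same amount, and the others are unchanged.
Simultaneous swaps involve disjoint adjacent pairs and do not affect each other.
Summing over the swaps and using downward induction on $k$ gives the claim.
\end{proof}

\subsection{The Hessian of the smoothed function}

\begin{mdframed}
\begin{lemma}\label{lem:cross}
Let $\zeta$ be a random vector with a compactly supported Lipschitz density $\varphi$, and
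let $w^\zeta_{ij}(y)=-\partial_i\partial_j\E\hat f(y+\zeta)$ for $i\ne j$. Then
$w^\zeta_{ij}(y)\ge0$, with equality if the support of $y+\zeta$ misses the hyperplane
$\{z_i=z_j\}$. For $i\in T$, $j\notin T$, and every bounded measurable $\chi$ with compact
support,
\begin{equation}\label{eq:cross}
\int_\R\chi(u)\,w^\zeta_{ij}(y+u\one_T)\,du=\E\big[c^T_{ij}(Y)\,\chi(Y_j-Y_i)\big],
\qquad Y=y+\zeta .
\end{equation}
\end{lemma}
\end{mdframed}

\begin{proof}
Differentiating $\partial_i\E\hat f(y+\zeta)=\int g(z)_i\,\varphi(z-y)\,dz$ gives
$w^\zeta_{ij}(y)=\int g(z)_i\,\partial_j\varphi(z-y)\,dz$. Fix distinct values $z_{-j}$ for the
coordinates other than $z_j$. As a function of $z_j$, the entry $g(z)_i$ is constant except
for a drop at $z_j=z_i$. The size $c(z_{-j})\ge0$ of this drop is the second difference
in~\eqref{eq:c} at the set $S=\{l\ne i,j:z_l>z_i\}$. Integrating in $z_j$ yields
\[
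w^\zeta_{ij}(y)=\int c(z_{-j})\,\varphi(z-y)\big|_{z_j=z_i}\,dz_{-j},
\]
which proves the first two assertions.

Now replace $y$ by $y+u\one_T$, multiply by $\chi(u)$ and integrate in $u$. Change variables
from $(z_{-j},u)$ to $Y=z-u\one_T$, where $z_j=z_i$. This map is linear with determinant
$\pm1$, and $u=Y_j-Y_i$. The condition $z_l>z_i$ becomes $Y_l>Y_i$ for $l\in T$, and
$Y_l>Y_j$ for $l\notin T$. Hence $c(z_{-j})=c^T_{ij}(Y)$, and~\eqref{eq:cross} follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Note that $Y=x+\xi$ lies in $[0,\frac32]^n$ and has distinct coordinates almost surely.
The padding cancels in the first moment, so the first identity is twice the expectation
of $g(Y)-\tilde g$ in~\eqref{eq:svrg}.

For the second identity, fix $i<j$ and let $m=k(i,j)$. By~\eqref{eq:laplacian}, the
coefficient of $(e_j-e_i)(e_j-e_i)^\top$ in $\nabla^2\Phi(x)$ is
\[
2\sum_{k=1}^{\ell}\int_0^2\delta(u)\,w_{ij}(x+a^k+u\one_{T_k})\,du .
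\]
The terms with $k>m$ vanish, by~\eqref{eq:sep} and Lemma~\ref{lem:cross}. The terms with
$k<m$ add up to $b_{ij}(x)$. For $k=m$, apply~\eqref{eq:cross} at the point $x+a^m$ with
$\chi=\delta\cdot\one_{(0,2]}$. Since $a^m_i=a^m_j$ and $Y_j-Y_i\le\frac32$, this term equals
\[
2\,\E\big[c_{ij}(Y)\one\{Y_j>Y_i\}\,\delta(Y_j-Y_i)\big].
\]
These are exactly the contributions of the second and first lines of~\eqref{eq:lambda} to
$\int\delta\,\omega\omega^\top d\lambda_x$.

Finally, $\|\nabla f_\mu\|_1\le3$ and $\|x\|_\infty\le1$, so $|\Phi(x)|$ and
$\|\nabla\Phi(x)\|_1$ are each at most $6\ell I$. Their sum is at most
$6\ell\mu(1+\ln(2/\mu))\le9\kappa\ln(n/\mu)$.
\end{proof}

\section{Proofs for Section~\ref{sec:algo}}\label{app:epoch}

We first check that the process is well defined. The flight acts separately on each pair
$(x_i,p_i)$ and conserves $\tilde g_ix_i+|p_i|$, also at the walls. Discard the null set of
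states where this quantity equals $0$ or $\tilde g_i$ for some $i$. From any other state
there are finitely many reflections and sign changes in bounded time. The time-$t$ flight
map $\phi_t$ is invertible and piecewise affine, and each piece is a composition of
translations, shears and maps $(x_i,p_i)\mapsto(-x_i,-p_i)$. It therefore preserves
Lebesgue measure.

The total mass of $\lambda_x$ is bounded in $x$, and $1/\delta\le4/\mu$ on its support, so the
total jump rate is bounded. Flights and jumps both preserve absolute continuity. Hence the
process is defined for all times, almost surely avoids the discarded set, and has a
density $\varrho_t$ at each time $t$.

\subsection{Proof of Lemma~\ref{lem:energy}}

Let $H(x,p)=U(x)+\|p\|_1$ and $\pi=e^{-H/\tau}$, which is integrable on $Q\times\R^n$.

\paragraph{Invariance.}
For a density $\varrho$, let $J\varrho$ be the rate at which jumps bring mass to a state minus
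the rate at which they remove it. The operator $J$ is bounded on $L^1$. The forward
equation along the flight is
\begin{equation}\label{eq:forward}
\varrho_t\circ\phi_t=\varrho_0+\int_0^t(J\varrho_{t'})\circ\phi_{t'}\,dt',
\end{equation}
and by Gr\"onwall's inequality it has a unique solution in $L^1$. We show that
$\varrho_t\equiv\pi$ is a solution.

Fix a state $(x,p)$ and a type $(\omega,\delta)$. For $\alpha\ge0$ put
$q(\alpha)=\pi(x,p+\alpha\omega)$ and
$\nu(\alpha)=\ip{\operatorname{sign}(p+\alpha\omega)}{\omega}$. Then $q'=-\nu q/\tau$ almost
everywhere. Per unit of $\lambda_x$, jumps of this type bring mass to $(x,p)$ at rate
\[
\int_0^\infty\frac1\tau\Big(\frac1\delta+\nu(\alpha)\Big)q(\alpha)\,
\frac{e^{-\alpha/(\tau\delta)}}{\tau\delta}\,d\alpha
=-\frac1{\tau\delta}\int_0^\infty\frac d{d\alpha}\Big[q(\alpha)e^{-\alpha/(\tau\delta)}\Big]d\alpha
=\frac{q(0)}{\tau\delta}.
\]
They remove mass at rate $\frac1\tau(\frac1\delta+\ip v\omega)\,q(0)$. Subtracting, integrating
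against $\lambda_x$ and using Lemma~\ref{lem:moments}, we get
\[
J\pi=-\frac2\tau\,\ip{v}{\nabla f_\mu(x)-\tilde g}\,\pi .
\]
On the other hand,
$H=\big[\ip{\tilde g}{x}+\|p\|_1\big]+2\big[f_\mu(x)-\ip{\tilde g}{x}\big]$, and the flight
conserves the first bracket. So $t\mapsto\pi\circ\phi_t$ is absolutely continuous, with
derivative $(J\pi)\circ\phi_t$. This is~\eqref{eq:forward} for $\varrho_t\equiv\pi$.

\paragraph{The energy bound.}
The initial state satisfies $\|x_0-\tilde x\|_\infty\le3\kappa$ and
$\|p_0\|_1\le n\tau=\mu\le\kappa$. The function $\hat f+D$ is $9$-Lipschitz and equals
$\hat f(\tilde x)$ at $\tilde x$. By~\eqref{eq:U},
\[
H(x_0,p_0)\le H_0:=\hat f(\tilde x)+34\kappa .
\]
Thus $\varrho_0\le(2\mu\tau)^{-n}e^{H_0/\tau}\pi$. The evolution of densities is linear,
preserves positivity and fixes $\pi$, so $\varrho_t$ satisfies the same bound. It follows that
\[
\E\exp\Big(\frac{H(x_t,p_t)}\tau-\|p_t\|_1\Big)
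\le(2\mu\tau)^{-n}e^{H_0/\tau}\int_{Q\times\R^n}e^{-\|p\|_1}\,dx\,dp
=(\mu\tau)^{-n}e^{H_0/\tau}.
\]
By Jensen's inequality,
\[
\E\big[U(x_t)+(1-\tau)\|p_t\|_1\big]\le H_0+\mu\ln(n/\mu^2)\le H_0+\varsigma .
\]
Using~\eqref{eq:U} again, together with $40\kappa\le20\varsigma$, we obtain
\begin{equation}\label{eq:almost}
\E\big[\hat f(x_t)-f^*+D(x_t)+(1-\tau)\|p_t\|_1\big]\le\hat f(\tilde x)-f^*+21\varsigma .
\end{equation}
The quantities $\hat f(x_t)-f^*$ and $D(x_t)$ are non-negative. Also
$\hat f(\tilde x)-f^*\le2+6\kappa\le5$ and $\tau\le\min\{\frac18,\frac\varsigma8\}$.
So~\eqref{eq:almost} gives
\[
\tau\,\E\|p_t\|_1\le\frac\tau{1-\tau}(5+21\varsigma)\le10\tau+3\varsigma\le5\varsigma .
\]
Adding this to~\eqref{eq:almost} proves the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:virial}}

Consider
\[
\Lambda_t=\ip{p_t+\nabla\Phi(x_t)}{x_t-x^*}-\Phi(x_t).
\]
It changes in three ways.
\begin{enumerate}
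\item During the flight, $\ip pv=\|p\|_1$ and the two terms $\pm\ip{\nabla\Phi(x)}{v}$ cancel.
The derivative of $\Lambda$ is therefore
\[
\|p\|_1+\ip{-\tilde g+\nabla^2\Phi(x)v}{x-x^*}.
\]
\item A reflection at $x_i=1$ changes $\Lambda$ by $-2|p_i|(1-x_i^*)\le0$. A reflection at
$x_i=0$ changes it by $-2|p_i|x_i^*\le0$.
\item A jump of type $(\omega,\delta)$ changes $p$ by $-\tau\delta\omega$ on average.
By~\eqref{eq:rate} and Lemma~\ref{lem:moments}, jumps change $p$ at the mean rate
\[
-\int\big(\omega+\delta\,\omega\omega^\top v\big)\,d\lambda_x
=-2\big(\nabla f_\mu(x)-\tilde g\big)-\nabla^2\Phi(x)v .
\]
The rates are bounded and the jump sizes are integrable, so the compensated sum of the
jumps of $\Lambda$ has mean zero.
\end{enumerate}
The Hessian terms in the first and third items cancel. Since
$\nabla U=2\nabla f_\mu-\tilde g$, we are left with
\[
\E\Lambda_4-\E\Lambda_0\le\int_0^4\E\big[\|p_t\|_1-\ip{\nabla U(x_t)}{x_t-x^*}\big]\,dt .
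\]
As $\|x_t-x^*\|_\infty\le1$, Lemma~\ref{lem:moments} gives
$|\Lambda_t|\le\|p_t\|_1+9\varsigma$. By Lemma~\ref{lem:energy},
\[
\E\Lambda_0-\E\Lambda_4\le\mu+\big(\hat f(\tilde x)-f^*+26\varsigma\big)+18\varsigma
\le\hat f(\tilde x)-f^*+45\varsigma .
\]
The last two displays prove the lemma.\qed

\subsection{Proof of Theorem~\ref{thm:epoch}}

Let $t$ be the uniform time in $[0,4]$ drawn by the algorithm, and write
$G=\hat f(\tilde x)-f^*$. By the definition of $D$, for $x\in Q$,
\[
\ip{\tilde g}{x-x^*}=\hat f(x)-f^*-D(x)+D(x^*)\le\hat f(x)-f^*+D(x^*).
\]
We use $2\nabla f_\mu=\nabla U+\tilde g$, then Lemma~\ref{lem:virial}, and then
Lemma~\ref{lem:energy}:
\begin{align*}
2\,\E\ip{\nabla f_\mu(x_t)}{x_t-x^*}
&\le\E\big[\|p_t\|_1+\hat f(x_t)-f^*\big]+D(x^*)+\tfrac14(G+45\varsigma)\\
&\le G+26\varsigma+D(x^*)+\tfrac14(G+45\varsigma)\\
&\le\tfrac54\,\Gamma(\tilde x)+38\varsigma .
\end{align*}
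The last step uses~\eqref{eq:merit} and $D(x^*)\ge0$. Finally, $\tilde x^+=x_t+\xi$ with a
fresh $\xi$, so
\[
\E\,\Gamma(\tilde x^+)=\E\ip{\nabla f_\mu(x_t)}{x_t-x^*}+\E\ip{g(x_t+\xi)}{\xi}
\le\tfrac58\,\Gamma(\tilde x)+19\varsigma+3\kappa .
\]
Since $3\kappa\le2\varsigma$, the theorem follows.\qed

\section{Proofs for Section~\ref{sec:sim}}\label{app:sim}

\subsection{Proof of Lemma~\ref{lem:samplers}}

\paragraph{The sampler $\mathsf{Grid}$.}
List $T$ as $i_1,i_2,\dots$ and its complement as $j_1,j_2,\dots$, both by decreasing $y$.
Let $F(\alpha,\gamma)=f(\{i_1,\dots,i_\alpha\}\cup\{j_1,\dots,j_\gamma\})$. Then
\[
c^T_{i_\alpha j_\gamma}(y)=F(\alpha,\gamma-1)+F(\alpha-1,\gamma)-F(\alpha-1,\gamma-1)-F(\alpha,\gamma).
\]
The sum of these non-negative numbers over any rectangle of indices telescopes to four
values of $F$. So we can draw a cell of any rectangle of positive weight, with probability
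proportional to its weight, by halving the rectangle at most $2\ell$ times. The whole grid
has weight $W=f(T)+f([n]\setminus T)-f([n])\le3$. We draw a cell of the whole grid with
probability $W/3$, and otherwise return nothing.

\paragraph{The sampler $\mathsf{Cut}$.}
Let $S=\{Y>\theta\}$, and give each pair $i<j$ the weight
$c_{ij}(Y)\one\{i\notin S,\,j\in S\}$. Let $B$ be a block of level $k$, and let $P_B$ be the
set of elements that precede it. The set $P_B\cup(S\cap B)$ is a prefix of $Y+a^k$. Take the
inner product of its indicator with the identity of Lemma~\ref{lem:decomp}. Each pair in
that sum lies within one block of level $k$, and pairs outside $B$ contribute zero. We get
\[
r\big(P_B\cup(S\cap B)\big)=\sum_{i<j,\ i,j\in B}c_{ij}(Y)\,\one\{i\notin S,\,j\in S\}.
\]
So one query gives the weight of the pairs inside a block, and the total weight is $r(S)$.

Start with $B=[n]$. The pairs inside a block $B$ of level $k$ fall into three classes:
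those inside $B\cap T_k$, those inside $B\setminus T_k$, and those with one element in each.
The first two weights come from the formula above, and the third from subtraction. Choose a
class with probability proportional to its weight. In the first two cases, recurse. In the
third, the pairs of positive weight lie in
$((B\cap T_k)\setminus S)\times((B\setminus T_k)\cap S)$. This is a rectangle in the grid of
$(Y+a^k,T_k)$, and we draw from it as above. The total cost is $\cO(\ell)$ queries.\qed

\subsection{Proof of Lemma~\ref{lem:envelope}}

We use the deterministic double greedy algorithm of~\cite{bfns}. Given a non-negative
submodular function on $N$ elements, it makes $\cO(N+1)$ queries and returns a set whose
value is at least one third of the maximum.

For $q\in\mathbb Z$ let $A_q=\{x^\circ>q\kappa\}$, and let $S_q$ maximize $r(S)$ subject to
$A_{q+3}\subseteq S\subseteq A_{q-2}$. Run double greedy on this interval of sets, and let
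$R_q$ be three times the value found. Then $r(S_q)\le R_q\le3r(S_q)$. Set $R(\theta)=R_q$ for
$\theta\in[q\kappa,(q+1)\kappa)$.

For such $\theta$ and $\|Y-x^\circ\|_\infty\le2\kappa$, we have
$A_{q+3}\subseteq\{Y>\theta\}\subseteq A_{q-2}$. This gives $r(\{Y>\theta\})\le R(\theta)$.

Each element belongs to $A_{q-2}\setminus A_{q+3}$ for five values of $q$. When this
difference is empty, the only set in the interval is one of the $n+1$ prefixes of $x^\circ$.
So $\cO(n)$ queries suffice in total.

It remains to bound the integral. Fix a residue class of $q$ modulo $5$. The sets
\[
\cdots\subseteq A_{q+3}\subseteq S_q\subseteq A_{q-2}\subseteq S_{q-5}\subseteq\cdots
\]
form a chain, so they are all prefixes of some vector $z$. The differences
$S_q\setminus A_{q+3}$ in this class are disjoint. Therefore
\[
\sum_{q\text{ in the class}}\big|r(S_q)-r(A_{q+3})\big|\le\|g(z)-\tilde g\|_1\le6 .
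\]
Summing over the five classes gives $\sum_qr(S_q)\le30+\sum_qr(A_q)$. For the same reason,
$\theta\mapsto r(\{x^\circ>\theta\})$ has total variation at most $6$. Its integral is
$D(x^\circ)$ by~\eqref{eq:lovasz}, so $\kappa\sum_qr(A_q)\le D(x^\circ)+6\kappa$. We conclude that
$\int R\le3\kappa\sum_qr(S_q)\le3D(x^\circ)+108\kappa$.\qed

\subsection{Proof of Theorem~\ref{thm:cost}}

\paragraph{Exactness.}
We compute the rate of proposals, given the past, for a fixed pair $i<j$. For the first two
kinds of clocks we state the rate relative to the law of $Y=x+\xi$, and write $u=Y_j-Y_i$.

If $0<u\le\mu$, only the short clock with $k=k(i,j)$ proposes the pair. It does so at rate
\[
\frac{24}\tau\cdot\frac{c_{ij}(Y)}3=\frac2{\tau\delta(u)}\cdot2c_{ij}(Y).
\]
If $u>\mu$, the long clock proposes it at rate
\[
\frac8{\tau\mu}\int_\R c_{ij}(Y)\one\{Y_i\le\theta<Y_j\}\,d\theta
=\frac{8u}{\tau\mu}\,c_{ij}(Y)=\frac2{\tau\delta(u)}\cdot2c_{ij}(Y).
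\]
The envelope has cancelled, so its dependence on the past has no effect. Together these
are $\frac2{\tau\delta}$ times the first line of~\eqref{eq:lambda}.

For the padding, let $m=k(i,j)$. Since $\xi=\xi^{(m)}+s_m\one_{T_m}$ with $s_m$ uniform on
$[0,\mu]$, Lemma~\ref{lem:cross} gives, for every $z\in\R^n$ and $y=z+\xi^{(m)}$,
\[
\mu\,w_{ij}(z)=\int_0^\mu w_{ij}^{\xi^{(m)}}(z+\alpha\one_{T_m})\,d\alpha
=\E\big[c^{T_m}_{ij}(y)\,\one\{0<y_j-y_i\le\mu\}\big].
\]
So each of the two signs is proposed at rate
\[
\frac12\sum_{k<m}\frac{48I}{\tau\mu}\int_0^2\frac{\delta(u)}I\cdot
\frac{\mu\,w_{ij}(x+a^k+u\one_{T_k})}3\,du=\frac4\tau\,b_{ij}(x).
\]
This is $\frac2{\tau\delta}$ times the second line of~\eqref{eq:lambda}, where $\delta=\frac12$.
Accepting with probability $\frac12(1+\delta\ip v\omega)\in[0,1]$ now gives
exactly~\eqref{eq:rate}.

\paragraph{Number of queries.}
We count rings during $[0,4]$. In expectation, the short clocks ring $\cO(\ell/\tau)$ times
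and the padding clocks ring $\cO(\ell^2I/(\tau\mu))=\cO(\ell^2\ln(n/\mu)/\tau)$ times.

The envelope is recomputed at deterministic times. By Lemmas~\ref{lem:energy}
and~\ref{lem:envelope}, at every time
\[
\E\int R\le3\big(\Gamma(\tilde x)+26\varsigma\big)+108\kappa\le3\big(\Gamma(\tilde x)+44\varsigma\big).
\]
So the long clock rings $\cO((\Gamma(\tilde x)+44\varsigma)/(\tau\mu))$ times in expectation.

Each ring costs $\cO(\ell)$ queries. The pivot gradient and all the envelopes together cost
$\cO(n/\kappa)$. Substituting $\tau=\mu/n$ completes the proof.\qed

\section{Proof of Corollary~\ref{cor:main}}\label{app:main}

Let $\kappa_s$ and $\varsigma_s$ be the values of $\kappa$ and $\varsigma$ in epoch $s$. For
$s\le K$ we have $3\epsilon/8<\Delta_s\le3$. Moreover $L\ge1$ and $\ell+1=\cO(L)$, so
\[
\varsigma_s=\Delta_s\,\frac{(\ell+1)\ln(nCL^2/\Delta_s)}{CL^2}
=\cO\Big(\frac{1+\ln C}C\Big)\Delta_s .
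\]
Fix $C$ so that $\kappa_s\le\frac12$ and $\varsigma_s\le\Delta_s/200$ for all $s\le K$. The first
pivot lies in $Q$. For $s\ge2$, the pivot $\tilde x^{s-1}$ is within
$\kappa_{s-1}=\frac43\kappa_s$ of $Q$. So Theorems~\ref{thm:epoch} and~\ref{thm:cost} apply in
every epoch, conditionally on its pivot.

\paragraph{Accuracy.}
We have $\Gamma(\tilde x^0)\le\|g(0)\|_1\le\Delta_0$. If
$\E\,\Gamma(\tilde x^{s-1})\le\Delta_{s-1}$, then Theorem~\ref{thm:epoch} gives
\[
\E\,\Gamma(\tilde x^s)\le\tfrac56\Delta_s+\tfrac{21}{200}\Delta_s\le\Delta_s .
\]
Let $\bar x$ be the projection of $\tilde x^K$ on $Q$. Every set $\{\bar x>\theta\}$ is a prefix
of $\tilde x^K$. By~\eqref{eq:lovasz} and~\eqref{eq:merit}, the output $S$ satisfies
\[
f(S)\le\hat f(\bar x)\le\hat f(\tilde x^K)+3\kappa_K\le f^*+\Gamma(\tilde x^K)+3\kappa_K .
\]
Hence $\E f(S)\le f^*+2\Delta_K\le f^*+\epsilon$.

\paragraph{Number of queries.}
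We have $\E\,\Gamma(\tilde x^{s-1})+44\varsigma_s=\cO(\Delta_s)$ and $\ln(n/\mu_s)=\cO(L)$. By
Theorem~\ref{thm:cost}, the expected cost of epoch $s$ is
\[
\cO\Big(\frac{nL^3}{\Delta_s}\,\big[L^3+L^2\big]\Big)=\cO\Big(\frac{nL^6}{\Delta_s}\Big).
\]
These costs form a geometric series with sum $\cO(nL^6/\epsilon)$. Choosing the best prefix
takes $n$ more queries.

\paragraph{High probability.}
Run the algorithm with accuracy $\epsilon/4$, and stop it with output $\emptyset$ if it exceeds
four times the bound on its expected number of queries. Since $f(S)\ge f^*$, two
applications of Markov's inequality show that such a run returns a set of value at most
$f^*+\epsilon$ with probability at least $\frac12$. The best of
$\lceil\log_2(1/\beta)\rceil$ independent runs fails with probability at most $\beta$.\qed

\end{document}
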